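\documentclass[11pt, leqno]{amsart}

\usepackage{amssymb,amsmath,amsthm}
\usepackage{mathrsfs}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\g}{\mathfrak g}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\va}{\varpi}
\newcommand{\uqpg}{U_q'(\g)}
\newcommand{\Cg}{\mathscr C_\g}
\newcommand{\Rnorm}{R^{\rm norm}}
\newcommand{\pos}{\operatorname{pos}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\seteq}{\mathbin{:=}}

\title{The unitary dual of quantum affine algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
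\keywords{Quantum affine algebra, unitary representation, Kirillov--Reshetikhin module, normalized $R$-matrix}
\subjclass[2020]{17B37, 81R50, 82B23}

\begin{document}

\begin{abstract}
We classify the finite dimensional irreducible unitary representations of the quantum
affine algebra $\uqpg$, for every affine type, twisted or untwisted, and every real
$0<q<1$. They are the tensor products of Kirillov--Reshetikhin modules centered on the
unit circle and of complementary series, each of which ends at the first pole of a
normalized $R$-matrix. Hence unitarity can be read off from the Drinfeld polynomials, one
node at a time. It follows that any tensor product of irreducible unitary
representations is irreducible, and that the transfer matrices of the corresponding
spin chains are simultaneously diagonalizable.
\end{abstract}

\maketitle

\section*{Introduction}

Let $\g$ be an affine Kac--Moody algebra and let $\Cg$ be the category of finite
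dimensional integrable modules over the quantum affine algebra $\uqpg$. For simple
modules $M$ and $N$, the reducibility of $M\otimes N_z$ is governed by the normalized
$R$-matrix $M\otimes N_z\to N_z\otimes M$ and its denominator $d_{M,N}(z)$
\cite{AK,Kas02,KKKO}. For fundamental representations, Oh \cite{Oh} completed the
list of denominators in the classical affine types. For recent work on
Kirillov--Reshetikhin modules and beyond, see \cite{CFM,OSc}.

For reductive groups, the poles of intertwining operators are wanted for a further
reason: they bound the complementary series, and so they enter the classification of
unitary representations. The model result is the following.

\medskip\noindent
\textbf{Theorem} \cite{T} \ The irreducible unitary representations of $p$-adic general
linear groups are the parabolically induced products of Speh representations and of
their complementary series.
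\medskip

The same question makes sense for $\uqpg$. When $q$ is real, $\uqpg$ is a Hopf
$*$-algebra, and its unitary modules are those on which one can build a spin chain with
an invariant positive inner product. The purpose of this paper is to determine all the
simple ones.

Positivity has so far been studied mainly near $q=0$, for the sake of crystal bases.
The fundamental representations carry a polarization \cite{BN,Kas02,N04}. The fusion
construction of \cite{KMN2} puts an invariant form on Kirillov--Reshetikhin modules, and
its positivity near $q=0$ was verified in the non-exceptional types by explicit norm
computations \cite{OS08}. At $q=1$, the unitary loop modules were found in \cite{CP86};
they come from evaluation modules at points of the unit circle. We know of no earlier
classification for $\uqpg$ of general type.

Fix a real number $0<q<1$. To each node $i\in I_0$ we attach a number $0<p_i<1$, equal
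to $q_i$ except at one node in type $A^{(2)}_{2n}$ (see Appendix~\ref{app}). Let $L(m)$
be the simple module whose highest monomial is $m$. The variables $Y_{i,a}$ are
normalized so that $L(Y_{i,1})=V(\va_i)$. Set
\begin{align*}
W^{(i)}_k(a)&\seteq L\big(Y_{i,ap_i^{1-k}}Y_{i,ap_i^{3-k}}\cdots Y_{i,ap_i^{k-1}}\big),\\
C^{(i)}_k(\zeta,t)&\seteq W^{(i)}_k(\zeta p_i^{t})\otimes W^{(i)}_k(\zeta p_i^{-t}).
\end{align*}
Thus $W^{(i)}_k(a)$ is the Kirillov--Reshetikhin module with center $a$. We call
$$W^{(i)}_k(\zeta)\quad\text{and}\quad C^{(i)}_k(\zeta,t)
\qquad(i\in I_0,\ k\ge1,\ |\zeta|=1,\ 0<t<1)$$
the \emph{basic modules}. Our main result is the following.

\medskip\noindent
\textbf{Theorem} (Theorem \ref{thm:main}) \ Let $\g$ be of any affine type, and let
$m=\prod Y_{i,a}^{n_i(a)}$ be a dominant monomial. The following are equivalent.
\begin{enumerate}[(i)]
\item $L(m)$ is unitary.
\item $L(m)$ is a tensor product of basic modules.
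\item For all $i\in I_0$ and $a\in\C^\times$ we have $n_i(a)=n_i(1/\bar a)$, and
$$n_i(a)\ge n_i(b)\quad\text{whenever}\quad b\in ap_i^{2\Z}\ \text{ and }\
\big|\log|a|\big|\le\big|\log|b|\big| .$$
\end{enumerate}
\medskip

In particular, as a set, the finite dimensional unitary dual of $\uqpg$ is a product of $|I_0|$ copies of
the one for $\widehat{\mathfrak{sl}}_2$. We also conclude that
\begin{enumerate}[(a)]
\item every tensor product of unitary simple modules is simple,
\item the denominator between any two Kirillov--Reshetikhin modules has no zero in an
explicit annulus, and each complementary series $C^{(i)}_k(\zeta,t)$ ends exactly at the
first pole of the $R$-matrix,
\item on a unitary simple module, the transfer matrices with a unitary twist have a
common orthonormal eigenbasis.
\end{enumerate}
Statement (a) is the analogue of Bernstein's irreducibility theorem \cite{Be}. We do not
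treat infinite dimensional representations or non-real $q$.

The outline of the proof is the one invented by Tadi\'c \cite{T}: complete a given
unitary module to a product of known ones, and then use unique factorization in the
Grothendieck ring. The idea of reaching Speh representations through the ends of
complementary series is also taken from the $p$-adic theory \cite{Ba,T}, and Lapid and
M\'inguez \cite{LM} showed there that Bernstein's theorem can be bypassed. Our task is
to establish the inputs of this scheme for $\uqpg$, uniformly in the type and for
every value of $q$. In place of Bernstein's theorem we use
Proposition~\ref{prop:U0}, which combines a bound on the length of
$M\otimes N^{\otimes k}$ with an argument of Kang, Kashiwara, Kim and Oh \cite{KKKO}.

Section 1 collects what we need on $q$-characters and Hermitian forms. In Section 2 we
show that the fundamental representations are unitary for every $0<q<1$. Section 3
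contains the simplicity and factorization results. In Section 4 we construct the
complementary series, prove the classification, and derive (a)--(c). The appendix lists
the constants for each type.

\section{Quantum affine algebras and Hermitian forms}

\subsection{Quantum affine algebras and their representations}
Let $I=\{0,1,\ldots,n\}$ index the simple roots $\alpha_i$ of $\g$, and put
$I_0=I\setminus\{0\}$. We choose the node $0$ as in \cite{Kac}, except in type
$A^{(2)}_{2n}$, where $\alpha_0$ is the longest simple root and $\alpha_n$ the shortest.
Let $\g_0$ be the simple Lie algebra attached to $I_0$.

Fix a real number $0<q<1$ and put $q_i=q^{(\alpha_i,\alpha_i)/2}$. We write $U=\uqpg$
for the $\C$-algebra with generators $e_i,f_i,K_i^{\pm1}$ $(i\in I)$ and the
Drinfeld--Jimbo relations (see \cite[\S1.1]{Oh}). Its coproduct is
$$\Delta(K_i)=K_i\otimes K_i,\quad \Delta(e_i)=e_i\otimes K_i^{-1}+1\otimes e_i,\quad
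\Delta(f_i)=f_i\otimes1+K_i\otimes f_i .$$
A \emph{module} always means a finite dimensional $U$-module on which each $K_i$ is
diagonalizable with eigenvalues in $q_i^{\Z}$. Modules form a rigid monoidal category
$\Cg$. We regard their weights as weights of $\g_0$, and we denote by $\va_i$
$(i\in I_0)$ the level zero fundamental weights. For $z\in\C^\times$, the module $M_z$ is
$M$ with $e_0$ and $f_0$ replaced by $ze_0$ and $z^{-1}f_0$.

The formulas for $\Delta$ show that, for any submodule $X\subset M\otimes N$,
\begin{equation}\label{eq:sub}
\{u\in M\mid u\otimes N\subset X\}\ \text{ and }\ \{v\in N\mid M\otimes v\subset X\}
\ \text{ are submodules.}
\end{equation}

For $i\in I_0$, let $d_i$ be the least positive integer such that $\alpha_i+d_i\delta$ is
a root. Put
$$p_i=\begin{cases}q_i^2&\text{if $\g=A^{(2)}_{2n}$ and $i=n$,}\\ q_i&\text{otherwise,}\end{cases}
\qquad\qquad \theta_i=p_i^{1/d_i}.$$

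\subsection{$q$-characters}
Let $\chi_q$ be the $q$-character, with values in the ring of Laurent polynomials in the
variables $Y_{i,a}$ $(i\in I_0,\ a\in\C^\times)$; see \cite{FR} for the untwisted types
and \cite{H10} for the twisted types. A summary covering both is in \cite[\S3]{Nao}.
Let $A_{i,a}$ be the simple root monomials. The weights of $Y_{i,a}$ and $A_{i,a}$ are
$\va_i$ and $\alpha_i$. A monomial is \emph{dominant} if all its exponents are
non-negative. We write $m'\le m$ if $m'/m$ is a product of $A_{j,b}^{-1}$'s.

We use the following known facts. They hold whenever $q$ is not a root of unity.

\begin{enumerate}[\bf(Q1)]
\item \cite{CP95,CP98,FM,FR,H10} The simple modules $L(m)$ are indexed by the dominant
monomials $m$. The monomial $m$ occurs once in $\chi_q(L(m))$, and all the other
monomials are smaller. The twist $M\mapsto M_z$ replaces $Y_{i,a}$ by $Y_{i,az^{d_i}}$.
The map $\chi_q$ is an injective ring homomorphism on the Grothendieck ring $K(\Cg)$,
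and $K(\Cg)$ is the polynomial ring over $\Z$ in the classes $x_{i,a}\seteq[L(Y_{i,a})]$.
In particular it is commutative.

\item Call $\pos(Y_{i,a})\seteq d_i^{-1}\log_q|a|$ the \emph{position} of $Y_{i,a}$. By
its definition, $A_{i,a}$ is the product of $Y_{i,ap_i^{-1}}Y_{i,ap_i}$ and of inverses
of variables whose positions lie strictly between $\pos(Y_{i,ap_i^{-1}})$ and
$\pos(Y_{i,ap_i})$. Hence the $A_{i,a}$ are multiplicatively independent.

\item \cite[Theorem 3.2]{N03}, \cite[Lemma 4.4]{H06}, \cite{H10} Let $k\ge1$, and let $m$
be the highest monomial of the Kirillov--Reshetikhin module $W^{(i)}_k(a)$ defined in
the introduction. Every other monomial $m'$ of this module satisfies
$m'\le mA_{i,ap_i^k}^{-1}$.

\item \cite{H06,H10,N03} The dimension of $L(Y_{i,a})$ does not depend on $q$. This is a
special case of the Kirillov--Reshetikhin character formula.

\item \cite{FR,H10} Let $M$ be a module, and let $v$ be a highest weight vector of
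$N=L(m)$. One of the two products $M\otimes N$ and $N\otimes M$, which we denote by
$M\boxtimes N$, has the following property. Its subspace $M\boxtimes v$ is stable under
the Drinfeld generators $h_{j,r}$, and the $\ell$-weights of this subspace are the
monomials of $m\,\chi_q(M)$. This is the triangularity of $\Delta(h_{j,r})$, on which
the multiplicativity of $\chi_q$ rests. The order of the factors depends only on
conventions.
\end{enumerate}

We also recall that the Drinfeld generator $x^+_{j,r}$ is a non-zero multiple of $e_j$ if
$r=0$, and of $[h_{j,r},e_j]$ if $r\neq0$. In a simple module, the vectors killed by all
the $x^+_{j,r}$ form the highest weight line.

We write $m_N$ for the highest monomial of a simple module $N$, and we let
$W^{(i)}_0(a)$ be the trivial module. For a dominant monomial $m$, let $x^m$ be the
corresponding monomial in the $x_{i,a}$. By (Q1),
\begin{equation}\label{eq:tri}
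[L(m)]=x^m+\sum_{m'<m}c_{m'}x^{m'}\qquad(c_{m'}\in\Z).
\end{equation}

\subsection{Hermitian forms}
Let $*$ be the antilinear anti-involution of $U$ given by
\begin{equation}\label{eq:star}
K_i^*=K_i,\qquad e_i^*=q_i^{-1}K_i^{-1}f_i,\qquad f_i^*=q_i^{-1}K_ie_i\qquad(i\in I).
\end{equation}
It satisfies $\Delta\circ*=(*\otimes*)\circ\Delta$.

\begin{definition}
A sesquilinear form on a module is \emph{invariant} if $(xu,v)=(u,x^*v)$ for all
$x\in U$. A module is \emph{unitary} if it has a positive definite invariant Hermitian
form.
\end{definition}

Unitary modules are semisimple. They are closed under submodules, tensor products and
the twists $M\mapsto M_z$ with $|z|=1$. Distinct weight spaces are orthogonal for any
invariant form.

Let $M^\dagger$ be the space of antilinear functionals on $M$, with the action
$(x\varphi)(u)=\varphi(x^*u)$. The functor $M\mapsto M^\dagger$ is exact and
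contravariant, it preserves weights, and
\begin{equation}\label{eq:dagger}
(M\otimes N)^\dagger\simeq M^\dagger\otimes N^\dagger,\qquad
(M_z)^\dagger\simeq(M^\dagger)_{1/\bar z}.
\end{equation}
Invariant forms on $M$ correspond to homomorphisms $M\to M^\dagger$. So if $M$ is simple
and $M\simeq M^\dagger$, there is exactly one invariant form with $(v,v)=1$ for a chosen
highest weight vector $v$. It is non-degenerate, and by uniqueness it is Hermitian. We
call it the \emph{normalized form}. A simple module $M$ is unitary if and only if
$M\simeq M^\dagger$ and its normalized form is positive definite.

\section{The fundamental representations}

In this section we pass from the polarization near $q=0$ to an arbitrary $0<q<1$.

Let $\mathsf s$ be an indeterminate, standing for a root $q^{1/\gamma}$ such that all
the $q_i$ are integral powers of $\mathsf s$. Over $\Q(\mathsf s)$, the fundamental
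representation $V(\va_i)$ is absolutely simple, and its highest weight space has weight
$\va_i$ and dimension one. It has a global basis of weight vectors, in which the $e_j$
and $f_j$ have entries in $\Q[\mathsf s^{\pm1}]$ \cite{Kas02}. It also has a
\emph{polarization} \cite[\S4]{BN}, \cite[\S4]{N04}. This is a symmetric bilinear form
which is invariant for the linear anti-involution defined by the formulas
\eqref{eq:star}. Its Gram matrix $G(\mathsf s)$ in the global basis is regular at
$\mathsf s=0$, with $G(0)=1$, and the highest weight basis vector has norm $1$.

Specializing $\mathsf s$ and extending scalars to $\C$, we obtain a module over $U$,
again denoted by $V(\va_i)$.

\begin{proposition}\label{prop:fund}
For every $0<q<1$, the module $V(\va_i)$ is simple and unitary.
\end{proposition}

\begin{proof}
Let $V_c$ be the specialization at $\mathsf s=c\in(0,1)$. It has a composition factor of
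highest weight $\va_i$, which is of the form $L(Y_{i,a})$. When $c$ is transcendental,
this factor is all of $V_c$. By (Q4), the same holds for every $c$. So $V_c$ is simple.

Fix $c$, and let $r$ be the least integer such that $(\mathsf s-c)^rG(\mathsf s)$ is
regular at $c$. Its value at $c$ defines a non-zero invariant form on $V_c$. Since $V_c$
is simple, this form is non-degenerate, so it does not vanish on the highest weight
line. The corresponding entry of $G$ is $1$, and therefore $r=0$.

Thus $G(c)$ is a continuous family of invertible real symmetric matrices for
$0\le c<1$. As $G(0)=1$, all of them are positive definite.
\end{proof}

From now on we rescale the parameter $a$, separately for each $i$, so that
$V(\va_i)=L(Y_{i,1})$. The variables keep their positions. So $\pos(Y_{i,a})$ is still
an increasing function of $\log_{p_i}|a|$ for fixed $i$, and (Q1)--(Q5) remain valid.

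Let $m\mapsto m^\dagger$ be the multiplicative involution given by
$Y_{i,a}\mapsto Y_{i,1/\bar a}$.

\begin{corollary}\label{cor:dagger}
We have $L(m)^\dagger\simeq L(m^\dagger)$. Moreover $L(Y_{i,\zeta})$ is unitary if
$|\zeta|=1$.
\end{corollary}

\begin{proof}
We have $L(Y_{i,z^{d_i}})=V(\va_i)_z$, which gives the second assertion. By
\eqref{eq:dagger}, the functor $\dagger$ induces the ring automorphism
$x_{i,a}\mapsto x_{i,1/\bar a}$ of $K(\Cg)$. It sends simple modules to simple modules.
Comparing the terms of highest weight in \eqref{eq:tri} gives the first assertion.
\end{proof}

\section{Simple tensor products}

In \S\ref{sub:KR} and \S\ref{sub:irr} we fix $i\in I_0$, and we abbreviate $p=p_i$,
$W_k=W^{(i)}_k$ and $C_k=C^{(i)}_k$.

\subsection{Products of Kirillov--Reshetikhin modules}\label{sub:KR}
The next lemma is the right-negativity argument of \cite{FM}.

\begin{lemma}\label{lem:neg}
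Let $M=W_k(a)$ with $k\ge1$, and let $m\ne m_M$ be a monomial of $\chi_q(M)$. Let $m'$ be
a monomial in variables of position less than $\pos(Y_{i,ap^{k+1}})$. Then no monomial
$m''\le mm'$ is dominant.
\end{lemma}

\begin{proof}
By (Q3) we have $m''=m_Mm'B$, where $B$ is a product of $A_{j,b}^{-1}$'s, one of which is
$A_{i,ap^k}^{-1}$. Among these factors, choose $A^{-1}_{j,b}$ with $\pos(Y_{j,bp_j})$ as
large as possible. By (Q2), the variable $Y_{j,bp_j}$ has a negative exponent in $B$. Its
position is at least $\pos(Y_{i,ap^{k+1}})$, so it does not occur in $m_Mm'$.
\end{proof}

\begin{proposition}\label{prop:special}
Let $k\ge1$, $\zeta\in\C^\times$ and $0\le t<1$. Every tensor product of copies of
$W_k(\zeta p^t)$ and $W_k(\zeta p^{-t})$ is simple.
\end{proposition}

\begin{proof}
Since $t+k-1<-t+k+1$, all the variables in the highest monomials of the factors have
position less than $\pos(Y_{i,\zeta p^{-t+k+1}})$. By Lemma~\ref{lem:neg}, the
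$q$-character of the product has only one dominant monomial, and it occurs once.
\end{proof}

\begin{lemma}\label{lem:head}
Let $M=W_k(a)$ with $k\ge1$. Let $N$ be a simple module such that all the variables of
$m_N$ have position less than $\pos(Y_{i,ap^{k+1}})$, and put $X=M\boxtimes N$. If
$X\simeq X^\dagger$, then $X$ is simple.
\end{lemma}

\begin{proof}
Let $v$ be a highest weight vector of $N$, and let $S$ be a simple quotient of $X$. By
\eqref{eq:sub}, the subspace $M\boxtimes v$ generates $X$, so its image in $S$ is
non-zero. This image is stable under the $e_j$ $(j\in I_0)$ and, by (Q5), under the
$h_{j,r}$. Hence it is stable under all the $x^+_{j,r}$, and it contains a highest weight
vector of $S$. By (Q5) again, $m_S=m\,m_N$ for a monomial $m$ of $\chi_q(M)$.
Lemma~\ref{lem:neg} forces $m=m_M$.

Thus every simple quotient of $X$ is isomorphic to $L\seteq L(m_Mm_N)$. This is the only
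composition factor of $X$ of highest weight $\wt(m_Mm_N)$, and it occurs once. Since
$X\simeq X^\dagger$, the module $X$ has a submodule isomorphic to $L^\dagger$, which has
the same highest weight. So $L$ is both a submodule and a quotient of $X$, and having
multiplicity one, it is a direct summand. A complement has no simple quotient, so it is
zero.
\end{proof}

\begin{proposition}\label{prop:nested}
If $k\ge1$ and $|\zeta|=1$, then $W_{k+1}(\zeta)\otimes W_{k-1}(\zeta)$ is simple.
\end{proposition}

\begin{proof}
By Corollary~\ref{cor:dagger}, both factors are isomorphic to their images under
$\dagger$. So Lemma~\ref{lem:head} applies to $M=W_{k+1}(\zeta)$ and $N=W_{k-1}(\zeta)$.
The order of the factors does not matter, because $K(\Cg)$ is commutative.
\end{proof}

\subsection{Products of unitary modules}

\begin{proposition}\label{prop:U0}
Let $M$ and $N$ be unitary simple modules. Assume that $N^{\otimes k}$ is simple for all
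$k\ge1$. Then $M\otimes N$ is simple.
\end{proposition}

\begin{proof}
The module $M\otimes N^{\otimes k}$ is unitary, hence semisimple. Let $\ell_k$ be its
length, and let $S$ be one of its simple summands. By duality, the projection onto $S$
gives a non-zero homomorphism $N^{\otimes k}\to M'\otimes S$, where $M'$ is a dual of
$M$. It is injective, so $\dim S\ge(\dim N)^k/\dim M$. It follows that
$$\ell_k\le(\dim M)^2\qquad\text{for all }k.$$
On the other hand $\ell_{k+1}\ge\ell_k$, with equality only if $S\otimes N$ is simple for
every simple summand $S$.

Put $M_k=L(m_Mm_N^k)$. It is a summand of $M\otimes N^{\otimes k}$, so it is unitary. By
the above, $M_k\otimes N$ is simple for all large $k$. Since $M_0=M$, it remains to prove
that
$$M_{k+1}\otimes N\text{ is simple}\quad\Longrightarrow\quad M_k\otimes N\text{ is simple}.$$

Let $S\subset M_k\otimes N$ and $S'\subset N\otimes M_k$ be the submodules generated by
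the highest weight lines. Both tensor products are semisimple, so
$S\simeq S'\simeq M_{k+1}$. Hence $S'\otimes N$ is simple. So is $N\otimes S$, which has
the same class in $K(\Cg)$. These two submodules of $N\otimes M_k\otimes N$ both contain
its highest weight line, and therefore
$$N\otimes S=S'\otimes N.$$
We finish as in \cite{KKKO}. The right-hand side is stable under
$1\otimes1\otimes\End_\C(N)$, so $S$ is stable under $1\otimes\End_\C(N)$. This means that
$S=P\otimes N$ for a non-zero subspace $P\subset M_k$. By \eqref{eq:sub}, $P$ is a
submodule. Thus $P=M_k$ and $S=M_k\otimes N$.
\end{proof}

\subsection{Irreducible elements of the Grothendieck ring}\label{sub:irr}
The following argument is modeled on the one for Speh representations in \cite{T}.

\begin{proposition}\label{prop:irr}
For $k\ge1$, the class $[W_k(a)]$ is an irreducible element of $K(\Cg)$.
\end{proposition}

\begin{proof}
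Grade $K(\Cg)$ by giving $x_{j,b}$ the degree $\operatorname{ht}(\va_j)\in\Q_{>0}$, where
$\operatorname{ht}$ is the linear form equal to $1$ on the simple roots of $\g_0$. For a
non-zero element $P$ and $\varepsilon\ge0$, let $P_\varepsilon$ be its homogeneous
component of degree $\deg P-\varepsilon$. Put $F=[W_k(a)]$, and let $m$ be the highest
monomial of $W_k(a)$. By \eqref{eq:tri}, $F_0=x^m$, and $F_\varepsilon=0$ for
$0<\varepsilon<1$.

Suppose that $F=PQ$, where $P$ and $Q$ are not units. After changing signs, we have
$P_0=x^{m_1}$ and $Q_0=x^{m_2}$ with $m=m_1m_2$ and $m_1,m_2\neq1$. The monomial $m$ is
square-free. So $m_1$ and $m_2$ are coprime, and there are two consecutive variables
$Y_{i,b}$ and $Y_{i,bp^2}$ of $m$, of which one divides $m_1$ and the other divides
$m_2$. Put
$$m_3=mA_{i,bp}^{-1}.$$
By (Q2), $m_3$ is dominant, and it is divisible by neither $m_1$ nor $m_2$.

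We claim that $x^{m_3}$ occurs in $F_1$. The module $L(Y_{i,b})$ has the weight
$\va_i-\alpha_i$, so by (Q3) it has the monomial $Y_{i,b}A^{-1}_{i,bp}$. Hence $m_3$ occurs
in $\chi_q(x^m)$. It does not occur in $\chi_q(F)$, by (Q3), because $bp\ne ap^k$. For
$m'<m$, it occurs in $\chi_q(x^{m'})$ only if $m'=m_3$. So $c_{m_3}\ne0$ in
\eqref{eq:tri}, as claimed.

In particular, $P$ and $Q$ are not both homogeneous. Let $\varepsilon>0$ be the least
number with $(P_\varepsilon,Q_\varepsilon)\neq(0,0)$. Then
$$F_\varepsilon=P_\varepsilon x^{m_2}+x^{m_1}Q_\varepsilon .$$
If this were zero, then $x^{m_1}$ would divide $P_\varepsilon$. For degree reasons this
gives $P_\varepsilon=0$, and then $Q_\varepsilon=0$. Hence $F_\varepsilon\ne0$, and so
$\varepsilon\ge1$. It follows that $F_1=P_1x^{m_2}+x^{m_1}Q_1$. Thus every monomial of
$F_1$ is divisible by $x^{m_1}$ or by $x^{m_2}$, which contradicts the claim.
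\end{proof}

\section{The classification of unitary simple modules}

\subsection{General framework}
By a \emph{continuous family} we mean a family of module structures $M(t)$ on a fixed
vector space, in which the $K_j$ are constant and the $e_j$, $f_j$ depend continuously on
$t$. We need two principles for such families. The second is a finite dimensional
version of a theorem of Mili\v ci\'c \cite{Mi}.

\begin{lemma}\label{lem:deform}
Let $M(t)$, $0\le t\le1$, be a continuous family.
\begin{enumerate}[\rm(1)]
\item Suppose that $M(t)$ is simple and $M(t)\simeq M(t)^\dagger$ for all $t<1$. If
$M(0)$ is unitary, then $M(t)$ is unitary for all $t<1$.
\item If $M(t)$ is unitary for all $t<1$, then every composition factor of $M(1)$ is
unitary.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The invariant forms on $M(t)$ are the solutions of a linear system whose coefficients
are continuous in $t$. For $t<1$ the space of solutions has dimension one, so it varies
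continuously, and so does the normalized form. This form is Hermitian and
non-degenerate. Hence its signature is constant.

(2) For $t<1$, write the generators as matrices in an orthonormal basis of weight vectors
of $M(t)$, listing the weights in a fixed order. For each $j\in I$, the module $M(t)$ is
an orthogonal sum of simple modules over the subalgebra generated by $e_j,f_j,K_j^{\pm1}$.
On each summand the invariant form is unique up to a scalar. So the operator norms of
$e_j$ and $f_j$ depend only on the weights, and not on $t$.

Therefore our matrices converge along some sequence $t\to1$. The limit is a unitary
module $M'$. Every $x\in U$ satisfies
$$\operatorname{tr}_{M'}(x)=\lim\operatorname{tr}_{M(t)}(x)=\operatorname{tr}_{M(1)}(x).$$
The traces of non-isomorphic simple modules are linearly independent. So $M'$ and $M(1)$
have the same composition factors.
\end{proof}

\subsection{Kirillov--Reshetikhin modules and complementary series}

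\begin{theorem}\label{thm:basic}
Every basic module is simple and unitary, and all its tensor powers are simple.
\end{theorem}

\begin{proof}
The assertions on simplicity are in Proposition~\ref{prop:special}. Fix $i\in I_0$ and
$|\zeta|=1$, and drop $i$ from the notation. The module $W_0(\zeta)$ is trivial, and
$W_1(\zeta)$ is unitary by Corollary~\ref{cor:dagger}. Let $k\ge1$, and assume that
$W_{k-1}(\zeta)$ and $W_k(\zeta)$ are unitary. We show that $C_k(\zeta,t)$ for $0<t<1$ and
$W_{k+1}(\zeta)$ are unitary.

We have
$$C_k(\zeta,t)=W_k(\zeta)_{\theta^{t}}\otimes W_k(\zeta)_{\theta^{-t}}\qquad(0\le t\le1),$$
and this is a continuous family. For $t<1$ it is simple, and its highest monomial is fixed
by $\dagger$. For $t=0$ it is a tensor product of unitary modules. By
Corollary~\ref{cor:dagger} and Lemma~\ref{lem:deform}(1), $C_k(\zeta,t)$ is unitary for
all $t<1$.

At $t=1$, the highest monomial of $C_k(\zeta,1)$ is that of
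$$L\seteq W_{k+1}(\zeta)\otimes W_{k-1}(\zeta).$$
By Proposition~\ref{prop:nested}, $L$ is simple, so it is a composition factor of
$C_k(\zeta,1)$. By Lemma~\ref{lem:deform}(2), it is unitary. Its normalized form is the
product of the normalized forms of the two factors. Restricting it to
$W_{k+1}(\zeta)\otimes v$, where $v$ is the highest weight vector of $W_{k-1}(\zeta)$, we
see that the normalized form of $W_{k+1}(\zeta)$ is positive definite.
\end{proof}

\begin{corollary}\label{cor:prod}
If $M$ is a unitary simple module and $B_1,\ldots,B_r$ are basic modules, then
$M\otimes B_1\otimes\cdots\otimes B_r$ is simple and unitary.
\end{corollary}

\begin{proof}
Apply Theorem~\ref{thm:basic} and Proposition~\ref{prop:U0} repeatedly.
\end{proof}

\subsection{The unitary dual}

\begin{theorem}\label{thm:main}
Let $\g$ be of any affine type and let $0<q<1$. For a dominant monomial
$m=\prod Y_{i,a}^{n_i(a)}$, the following are equivalent.
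\begin{enumerate}[\rm(i)]
\item $L(m)$ is unitary.
\item $L(m)$ is a tensor product of basic modules.
\item For all $i\in I_0$ and $a\in\C^\times$ we have $n_i(a)=n_i(1/\bar a)$, and
$n_i(a)\ge n_i(b)$ whenever $b\in ap_i^{2\Z}$ and $\big|\log|a|\big|\le\big|\log|b|\big|$.
\end{enumerate}
The factors in {\rm(ii)} are unique up to order.
\end{theorem}

\begin{proof}
Theorem~\ref{thm:basic} shows that (ii) implies (i).

Assume (i). By Corollary~\ref{cor:dagger}, $m=m^\dagger$. So $m$ is a product of variables
$Y_{i,\zeta}$ with $|\zeta|=1$, and of pairs
$$y=Y_{i,\zeta p_i^{x}}\,Y_{i,\zeta p_i^{-x}}\qquad(|\zeta|=1,\ x>0).$$
Each $Y_{i,\zeta}$ is the highest monomial of a basic module. For each pair $y$, we can
find a basic module $B'$ and a basic or trivial module $B$ such that $y\,m_B=m_{B'}$.
Indeed, we may take
$$(B,B')=\begin{cases}
\big(W^{(i)}_{x-1}(\zeta),\ W^{(i)}_{x+1}(\zeta)\big)&\text{if $x\in\Z$,}\\[1ex]
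\big(C^{(i)}_{k-1}(\zeta,1-t),\ C^{(i)}_{k}(\zeta,t)\big)&\text{if $x=k-1+t$, $k\in\Z$, $0<t<1$.}
\end{cases}$$
Multiplying these identities, we obtain basic modules $B_1,\ldots,B_r$ and
$B_1',\ldots,B_s'$ such that
$$m\,m_{B_1}\cdots m_{B_r}=m_{B'_1}\cdots m_{B'_s}.$$
By Corollary~\ref{cor:prod}, the modules $L(m)\otimes B_1\otimes\cdots\otimes B_r$ and
$B_1'\otimes\cdots\otimes B_s'$ are simple. They have the same highest monomial, so
$$[L(m)]\,[B_1]\cdots[B_r]=[B_1']\cdots[B_s'].$$

The ring $K(\Cg)$ is a unique factorization domain with units $\pm1$. By
Proposition~\ref{prop:irr}, the right-hand side is a product of irreducible elements of
the form
\begin{equation}\label{eq:strip}
[W^{(i)}_k(a)]\qquad\text{with }p_i<|a|<p_i^{-1}.
\end{equation}
Hence $[L(m)]$ is a product of such elements, the sign being $+$ by \eqref{eq:tri}. Since
$L(m)\simeq L(m)^\dagger$, unique factorization shows that $[W^{(i)}_k(a)]$ and
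$[W^{(i)}_k(1/\bar a)]$ occur equally often in this product. So the factors with $|a|\ne1$
can be paired into complementary series, and $[L(m)]$ is the class of a tensor product of
basic modules. This proves (ii). The uniqueness follows from unique factorization as
well.

It remains to compare (ii) and (iii). By Corollary~\ref{cor:prod}, (ii) says exactly that
$m$ is a product of highest monomials of basic modules. Fix $i$ and $|\zeta|=1$, and write
$a=\zeta p_i^x$ with $x$ real. In a coset $\Lambda$ of $2\Z$ in $\mathbb R$, the non-empty
sets of the form
$$\{x\in\Lambda\mid|x|\le c\}$$
are exactly the finite strings $\{t+1-k,\,t+3-k,\ldots,\,t+k-1\}\subset\Lambda$ with $|t|<1$.
Hence the highest monomial of a basic module satisfies (iii). These conditions are
preserved under products, so (ii) implies (iii).

Conversely, assume (iii). On each coset $\Lambda$, the non-empty sets
$\{x\in\Lambda\mid n_i(\zeta p_i^x)\ge r\}$ for $r\ge1$ are strings of the above form.
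They express $m$ as a product of highest monomials of modules as in \eqref{eq:strip}. The
condition $n_i(a)=n_i(1/\bar a)$ matches the strings of center $t\neq0$ with the strings
of the same length and center $-t$. This gives (ii).
\end{proof}

\begin{corollary}\label{cor:U0}
Every tensor product of unitary simple modules is simple.
\end{corollary}

\begin{proof}
Combine Theorem~\ref{thm:main} with Corollary~\ref{cor:prod}.
\end{proof}

\subsection{Denominators and transfer matrices}
Let $M$ and $N$ be unitary simple modules. By Corollary~\ref{cor:U0}, $M\otimes N_z$ is
simple for $|z|=1$. By Burnside's theorem, simplicity is a Zariski open condition, so it
holds for all but finitely many $z$. For these $z$ there is a unique isomorphism
$$\Rnorm_{M,N}(z)\colon M\otimes N_z\longrightarrow N_z\otimes M$$
which sends $v_M\otimes v_N$ to $v_N\otimes v_M$, where $v_M$ and $v_N$ are highest weight
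vectors. It is the unique solution of a linear system with coefficients in
$\C[z^{\pm1}]$, so it is rational in $z$. Its denominator is $d_{M,N}(z)$.

\begin{corollary}\label{cor:denom}
Let $M=W^{(i)}_k(1)$ and $N=W^{(j)}_l(1)$ with $k,l\ge1$.
\begin{enumerate}[\rm(1)]
\item If $\theta_i\theta_j<|z|<(\theta_i\theta_j)^{-1}$, then $M\otimes N_z$ is simple and
$d_{M,N}(z)\ne0$.
\item We have $d_{M,M}(\theta_i^2)\,d_{M,M}(\theta_i^{-2})=0$.
\end{enumerate}
\end{corollary}

\begin{proof}
(1) Write $z=z_2/z_1$ with $\theta_i<|z_1|<\theta_i^{-1}$ and $\theta_j<|z_2|<\theta_j^{-1}$.
Each of $M_{z_1}$ and $N_{z_2}$ is a basic module or a tensor factor of one. By
Corollary~\ref{cor:prod} and the commutativity of $K(\Cg)$, the module
$M_{z_1}\otimes N_{z_2}$ is simple. So is its twist $M\otimes N_z$. If $\Rnorm_{M,N}$ had a
pole at $z$, its leading coefficient would be a non-zero homomorphism killing
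$v_M\otimes v_N$, which is impossible.

(2) Otherwise $\Rnorm_{M,M}$ and its inverse are both regular at $\theta_i^2$. Then
$X=W^{(i)}_k(p_i)\boxtimes W^{(i)}_k(p_i^{-1})$ is isomorphic to the product in the
opposite order, which is $X^\dagger$. By Lemma~\ref{lem:head}, $X$ is simple. Comparing
highest monomials and using Proposition~\ref{prop:nested}, we get
$$[W^{(i)}_k(p_i)]\,[W^{(i)}_k(p_i^{-1})]=[W^{(i)}_{k+1}(1)]\,[W^{(i)}_{k-1}(1)].$$
This contradicts Proposition~\ref{prop:irr} and unique factorization.
\end{proof}

Now let $M$ be a unitary simple module, and let $\kappa$ be a character of the weight
lattice. For $i\in I_0$, choose an orthonormal basis $\{v_a\}$ of $V(\va_i)$ consisting of
weight vectors. Write the normalized $R$-matrix
$R_i(z)\colon V(\va_i)_z\otimes M\to M\otimes V(\va_i)_z$ as
$$R_i(z)(v_a\otimes u)=\sum_bT_{ba}(z)u\otimes v_b .$$
The \emph{transfer matrices} with twist $\kappa$ are the operators
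$$\tau_i(z)=\sum_a\kappa(\wt v_a)\,T_{aa}(z)\in\End_\C(M).$$
The deduction of normality from unitarity below is familiar in type $A$; see for example
\cite{KMR}.

\begin{corollary}\label{cor:bethe}
If $\kappa$ takes values of modulus one, then $M$ has an orthonormal basis of common
eigenvectors of all the $\tau_i(z)$. This applies in particular to every tensor product of
Kirillov--Reshetikhin modules centered on the unit circle.
\end{corollary}

\begin{proof}
By Corollary~\ref{cor:U0}, $V(\va_i)_z\otimes V(\va_j)_w\otimes M$ is simple for generic
$z$ and $w$. So the normalized $R$-matrices satisfy the Yang--Baxter equation, because both
sides agree on the highest weight vector. Taking the twisted trace over the first two
factors shows that the $\tau_i(z)$ commute. It suffices to prove that their linear span is
stable under taking adjoints. By rationality, it is spanned by the $\tau_i(z)$ with
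$|z|=1$, even if we omit finitely many $z$.

Let $|z|=1$ and put $V=V(\va_i)_z$. Then $R_i(z)$ is an isomorphism of unitary simple
modules which preserves the norm of the highest weight vector. So it is an isometry, and
$$R_i(z)^{-1}(u\otimes v_b)=\sum_av_a\otimes T_{ba}(z)^*u .$$
Let $V^*$ be the dual of $V$ with the homomorphisms $V^*\otimes V\to\C$ and
$\C\to V\otimes V^*$, and let $\{v^a\}$ be the dual basis. Composing $R_i(z)^{-1}$ with
these two maps gives a homomorphism
$$V^*\otimes M\longrightarrow M\otimes V^*,\qquad
v^a\otimes u\longmapsto\sum_bT_{ba}(z)^*u\otimes v^b .$$
Since $\kappa(\wt v^a)=\overline{\kappa(\wt v_a)}$, its twisted trace is $\tau_i(z)^*$.

The dual of $V(\va_i)$ is simple, and its highest weight is a fundamental weight
$\va_{i^*}$. So $V^*\simeq V(\va_{i^*})_{cz}$ for a constant $c$. For all but finitely many
$z$, the above homomorphism is therefore a multiple of $R_{i^*}(cz)$. Hence $\tau_i(z)^*$ is
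a multiple of $\tau_{i^*}(cz)$.
\end{proof}

\begin{remark}
For $k=l=1$, Corollary~\ref{cor:denom} agrees with the formulas of \cite{Oh}. With the
normalization of $q$ used there, the zeros of $d_{V(\va_i),V(\va_i)}(z)$ closest to the unit
circle have modulus $q^2$ in types $A^{(2)}_{2n-1}$, $A^{(2)}_{2n}$ and $D^{(2)}_{n+1}$. In
type $B^{(1)}_n$ they have modulus $q^2$ for $i<n$, and modulus $q$ for $i=n$. These are the
numbers $\theta_i^2$. Theorem~\ref{thm:main} shows that, of all the poles, only these bound
unitary families. For example, by (iii), the simple module with highest monomial
$Y_{i,p_i^x}Y_{i,p_i^{-x}}$ is not unitary for any $x>1$, whatever the further poles and their
orders may be.
\end{remark}

\appendix
\section{The table of constants}\label{app}

The module $W^{(i)}_k(1)_z\otimes W^{(i)}_k(1)_{1/\bar z}$ is simple and unitary for
$\theta_i<|z|<\theta_i^{-1}$. In the table, ``short'' and ``long'' refer to the root system
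of $\g_0$.

\medskip
\begin{center}
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|c|c|c|c|c|}\hline
Type & node $i\in I_0$ & $d_i$ & $p_i$ & $\theta_i$\\ \hline
untwisted & any & $1$ & $q_i$ & $q_i$\\ \hline
$A^{(2)}_{2n-1}$, $D^{(2)}_{n+1}$, $E^{(2)}_6$ & short & $1$ & $q_i$ & $q_i$\\ \cline{2-5}
 & long & $2$ & $q_i$ & $q_i^{1/2}$\\ \hline
$D^{(3)}_4$ & short & $1$ & $q_i$ & $q_i$\\ \cline{2-5}
 & long & $3$ & $q_i$ & $q_i^{1/3}$\\ \hline
$A^{(2)}_{2n}$ & $i<n$ & $1$ & $q_i$ & $q_i$\\ \cline{2-5}
 & $i=n$ & $1$ & $q_n^2$ & $q_n^2$\\ \hline
\end{tabular}
\end{center}

\end{document}
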